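# Quadratic singularities of area-minimizing hypersurfaces are not generic in dimension 12

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $\Gamma\subset\mathbb R^{n+1}$ be a smooth, closed, oriented $(n-1)$-dimensional submanifold. The following is known about the minimizers bounded by a suitable small perturbation of $\Gamma$.

- They are smooth for $n+1=8$ (Hardt–Simon [HS]) and for $n+1\le10$ (Chodosh–Mantoulidis–Schulze [CMS1]).
- Their singular set has dimension at most $n-9-\varepsilon_n$ [CMS2]. X. Li [Li] proved a Minkowski version.
- The best result is due to Chodosh–Mantoulidis–Schulze–Wang [CMSW]: they are smooth for $n+1=11$, and $\dim_H\operatorname{sing}\le n-10-\epsilon_n$ in higher dimensions.

Let $C_{p,q}$ be the cone over the minimal product $S^p\times S^q\subset S^{p+q+1}$. A *quadratic cylinder* is a rotation of $C_{p,q}\times\mathbb R^k$, $k\ge0$. Any other nonflat minimizing cone is *exotic*. A singular point is *quadratic* if all its tangent cones are quadratic cylinders.

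For a nonflat minimizing cone $C$ of dimension $m$, define $\alpha=\alpha(C)\in(0,\frac{m-2}2]$ by requiring $-\alpha(m-2-\alpha)$ to be the bottom of the spectrum of $-(\Delta+|A|^2)$ on the regular part of the link. Let $a_m$ be the infimum of $\alpha$ over the closure of the set of exotic cones in $\mathbb R^{m+1}$, with $a_m=\infty$ if there are none. It is known that $a_7>2$ and $a_8\ge3-\sqrt2$ [Z, CMSW].

Below, $\dim$ is packing dimension, which dominates Hausdorff dimension. A negative bound means that the set is empty.

**Theorem 1.** Let $n\ge11$. There are arbitrarily $C^\infty$-small perturbations $\Gamma'$ of $\Gamma$ such that every minimizing integral current with boundary $[\![\Gamma']\!]$ has multiplicity one and satisfies:

(a) Its quadratic singular points form a set of dimension at most $n-11-\frac13$. In particular, in $\mathbb R^{12}$ it has no quadratic singular points.

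(b) Its singular set has dimension at most
$$\max\{\,n-11-\tfrac13,\quad n-8-a_7,\quad n-9-a_8\,\}.$$

**What is new.** The exponent in [CMSW, Theorem 1.4] is at least $n-10-\min\{a_7-2,\Delta\}$. Here $\Delta=0.405\ldots$ is the gap above $1$ in the degrees of Jacobi fields on cylinders over seven-dimensional quadratic cones (see (F5)). Their result leaves quadratic singularities in $\mathbb R^{12}$ open.

Part (a) unconditionally removes these singularities in $\mathbb R^{12}$, and lowers their dimension from $n-10.40\ldots$ to $n-11.33\ldots$ in general. Part (b) is never weaker than [CMSW]. It shows that **minimizers in $\mathbb R^{12}$ are generically smooth unless an exotic cone exists in $\mathbb R^8$ or $\mathbb R^9$.**

**What is not proved.** I know of no such cone, but their existence is open, so full smoothness in $\mathbb R^{12}$ remains conditional. The exponent in (b) is strictly smaller than that of [CMSW] unless an exotic cone in $\mathbb R^8$ has $\alpha\le2+\Delta$. I treat only the Euclidean Plateau problem.

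**Method.** Foliations, cone splitting and separation estimates come from [CMS1, CMS2], and the covering argument follows [FRS]. Second blow-ups and a fast/slow dichotomy come from [CMSW], which builds on non-concentration estimates relative to a cone [S1, Sz, ES].

The new tool is a non-concentration estimate for the difference of *two minimizers*, which may be far smaller than their distance to any cone. It lets us move one singular point onto another and compare the two surfaces directly.

Theorem 1 follows from a local statement. A *minimizer* is an open set $E$ of locally least perimeter whose boundary is the support of its perimeter measure.

**Theorem 2.** Let $\mathscr F$ be a family of minimizers in an open subset of $\mathbb R^{n+1}$, $n\ge11$, with pairwise disjoint boundaries. Let $\mathfrak t:\mathscr F\to\mathbb R$. Suppose that for each $E\in\mathscr F$ and each compact $A\subset\operatorname{reg}\partial E$ there is $K$ with
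$$|\mathfrak t(E')-\mathfrak t(E)|\le K\operatorname{dist}(A,\partial E')\qquad\text{for all }E'\in\mathscr F.\tag{1}$$
Then, for almost every $t$, the bounds (a) and (b) hold for every $E$ with $\mathfrak t(E)=t$.

## 2. Notation and quoted facts

We use freely the compactness, density and $\varepsilon$-regularity theorems for minimizers, and we pass to subsequences without comment. Constants $K$ may change from line to line. Cones are identified with either of the open sets they bound.

For a Killing field $Y$, which may be a constant vector, and a subspace $\Pi$, set
$$d_\rho(E,F)=\rho^{-n-1}|(E\triangle F)\cap B_\rho|,\qquad \|Y\|_\rho=\rho^{-n}\!\int_{\partial E\cap B_\rho}\!|Y\cdot\nu|,\qquad T_\Pi(\rho)=\sup_{e\in\Pi,\,|e|\le1}\|e\|_\rho .$$
The volume swept out by a flow satisfies
$$|(e^{-Y}E\,\triangle\, E)\cap A|\le\int_0^1\!\!\int_{\partial E\cap e^{tY}A}|Y\cdot\nu|\,dt.\tag{2}$$

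**(F1)** [CMS1, Lemma 2.7, Proposition 3.3] Entire minimizing boundaries that meet but do not cross coincide. If $C$ is a minimizing cone and $\partial C+z$ does not cross $\partial C$, then $z\in\operatorname{spine}C$. By blowing down, it follows that if $C,C'$ are minimizing cones and $\partial C'+z$ does not cross $\partial C$, then $\partial C'=\partial C$ and $z\in\operatorname{spine}C$.

**(F2)** [CN] The regularity scale $r_E\le1$ of a minimizer in $B_2$ satisfies $\int_{\partial E\cap B_1}r_E^{-6}\le K(n)$.

**(F3)** [Z, CMSW] We have $\alpha(C\times\mathbb R)=\alpha(C)$. In dimension $m$,
$$\alpha(C)\ge\kappa_m:=\tfrac{m-2}2-\sqrt{\tfrac{(m-2)^2}4-(m-1)}>1,$$
with equality for quadratic cones. Thus $\kappa_7=2$, $\kappa_8=3-\sqrt2$ and $\kappa_9>\frac43$.

The minimizing quadratic cones of dimension $m\le8$ are $C_{3,3},C_{2,4},C_{1,6},C_{2,5},C_{3,4}$. Their densities, approximately $1.473,\ 1.481,\ 1.523,\ 1.478,\ 1.466$, are distinct. Fix one of them and call it $C_0$. Put $k=n-m$, $\alpha=\kappa_m\le2$ and $\mathbf C=C_0\times\mathbb R^k$. Let $y\in\mathbb R^k$ be the coordinate on the spine and $r$ the distance to the spine. Let $\mathcal Q$ be the set of rotations of $\mathbf C$ and of its complement.

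**(F4)** [HS; CMSW, appendix on quadratic cones] The cone $C_0$ is strictly stable and strictly minimizing. There is an increasing family of minimizers $H_\lambda$, $\lambda\in\mathbb R$, whose boundaries foliate $\mathbb R^{m+1}$, with $H_0=C_0$ and $H_\lambda=|\lambda|^{1/(1+\alpha)}H_{\pm1}$. The leaves $\partial H_{\pm1}$ are smooth and transverse to rays. At infinity they are graphs over the cone of $\pm r^{-\alpha}+O(r^{-\alpha-c})$, $c>0$, with the corresponding derivative bounds. Put $M_\lambda=H_\lambda\times\mathbb R^k$.

**(F5)** [S1, S2; CMSW, §3] A Jacobi field on $\operatorname{reg}\partial\mathbf C\cap B_R$ with $\int r^{-2}v^2<\infty$ has, on smaller balls, an $L^2$-orthogonal expansion $v=\sum_{\lambda\in\Lambda}v_\lambda$ into homogeneous Jacobi fields of degree $\lambda$. Each $v_\lambda$ is a finite sum of terms $r^{\gamma_j}\psi_j\,P(r^2,y)$. Here $P$ is a polynomial and $r^{\gamma_j}\psi_j$ is a homogeneous Jacobi field on $C_0$ with $\gamma_j\ge-\alpha$. The set $\Lambda=\{\gamma_j+l:l=0,1,\dots\}$ is discrete.

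The Laplace eigenvalues of the link of $C_0$ are $(m-1)[i(i+p-1)/p+j(j+q-1)/q]$. Hence the fields on $C_0$ of degree at most $1$ are $r^{-\alpha}$, translations and rotations. For $m=7$ the next degree is at least $(\sqrt{61}-5)/2=1.405\ldots$, with equality for $C_{2,4}$. So for $m=7$,
$$\Lambda\cap(-\infty,1.4]=\{-2,-1,0,1\}.$$

## 3. Jacobi fields and Liouville theorems

For a Jacobi field on $\partial\mathbf C$, write $\|v\|_\rho=\rho^{-n}\int_{B_\rho}|v|$. Call $v$ *mild* if $r^\gamma v$ is locally bounded, including near the spine, for some $\gamma<3$.

**Lemma 3.** A mild field on $B_1$ has the expansion (F5). For $\rho\le1$ and $\theta\le\frac14$,
$$\|v_\lambda\|_\rho\le K_\lambda\|v\|_\rho,\qquad \Big\|v-\sum_{\lambda<\mu}v_\lambda\Big\|_\theta\le K_\mu\theta^{\mu}\|v\|_1 .$$

*Proof.* The Jacobi operator satisfies $\mathcal Lr^{-\gamma}=(\gamma-\alpha)(\gamma+\alpha+2-m)r^{-\gamma-2}<0$ for $2<\gamma<3$. Let $2<\gamma'<\gamma<\gamma''<3$. For a large constant $A$ and any $\eta>0$, the function
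$$Ar^{-\gamma'}+r^{-\gamma''}(|y-y_0|^2+\eta)$$
is a positive strict supersolution on $Z=\{r\le1,\ |y-y_0|\le1\}$. It dominates $r^{-\gamma}$ on $\partial Z$ and near $r=0$. The maximum principle and $\eta\to0$ give
$$|v(\cdot,y_0)|\le Kr^{-\gamma'}\sup_Zr^\gamma|v|.\tag{3}$$

So we may take $\gamma=\frac52$ and $\gamma'=\frac94$. Put $\delta=1-|X|$ and $S=\sup\delta^n\min(r/\delta,1)^\gamma|v|$, which is finite after slightly shrinking the ball. By (3), rescaled, this expression is at most $S/2$ where $r\le c\delta$. Elsewhere, interior estimates bound it by $K\|v\|_1$.

Hence $S\le K\|v\|_1$, and (3) gives $|v|\le Kr^{-9/4}\|v\|_1$ on $B_{1/2}$. Thus (F5) applies and $\|v\|_{L^2(B_{1/2})}\le K\|v\|_1$. Orthogonality and scaling give both estimates. ∎

In particular, an entire mild field of polynomial growth is a finite sum of homogeneous ones. It vanishes if $\|v\|_R\le KR^\mu$ for all $R>0$ and some $\mu\notin\Lambda$.

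A *model* is $\emptyset$, a half-space or some $M_\lambda$, up to rigid motions and complements. The class of models is closed under dilations and limits.

**Lemma 4.** Let $M$ be a model and $2<\gamma<3$.

(a) A Jacobi field on $\operatorname{reg}\partial M$ with $\int_{B_\rho(X)}|v|\le K\rho^{n-\gamma}$ for all balls is zero.

(b) An entire minimizer $F$ with $|(F\triangle M)\cap B_\rho(X)|\le K\rho^{n-\gamma}$ for all balls equals $M$.

*Proof.* The flat and trivial cases follow from the mean value inequality, $\varepsilon$-regularity and the density estimates. Let $M=M_\mu$.

(a) If $\mu=0$, then $|v|\le Kr^{-\gamma}$. Applying (3) at scale $R$ gives $|v|\le KR^{\gamma'-\gamma}r^{-\gamma'}$, and we let $R\to\infty$.

If $\mu\ne0$, then $|v|\le K(1+r)^{-\gamma}$, while the Jacobi field $\phi=|X\cdot\nu|$ is at least $c(1+r)^{-\alpha}$. So $v/\phi\to0$ as $r\to\infty$, uniformly in $y$. After translating in $y$ and taking a limit, a positive supremum of $|v|/\phi$ would be attained. This contradicts the strong maximum principle.

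(b) For large $r$, $\partial F$ is a graph over $\partial M$ of height $O(r^{-\gamma})$, uniformly in $y$. So for each $\lambda>\mu$ we have $F\subset M_\lambda$ outside some tube $\{r\le r(\lambda)\}$. In particular $F\subset M_\lambda$ everywhere for large $\lambda$.

Let $\lambda_0$ be the infimum of such $\lambda>\mu$. If $\lambda_0>\mu$, a limit of $y$-translates of $F$ touches $M_{\lambda_0}$ from inside. By (F1) it equals $M_{\lambda_0}$, contradicting the height bound. Hence $F\subset M$, and symmetrically $M\subset F$. ∎

**Linearization.** Suppose that $E_i,F_i$ are minimizers, $E_i$ converges to a model, $\varepsilon_i\to0$, and for some $\gamma\in(2,3)$, locally,
$$|(E_i\triangle F_i)\cap B_\rho(X)|\le K\varepsilon_i\rho^{n-\gamma}.\tag{4}$$
By interior estimates, the heights of $\partial F_i$ over $\partial E_i$, divided by $\varepsilon_i$, converge on the regular part to a Jacobi field $v$. We call it *the field of $F_i$*.

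By (4), the part of $E_i\triangle F_i$ within $\rho$ of the spine has local volume $O(\varepsilon_i\rho^{m-\gamma})$. Thus $\varepsilon_i^{-1}1_{E_i\triangle F_i}\,dX\rightharpoonup|v|\,d\mathcal H^n$. If the model is in $\mathcal Q$, then $v$ is mild and
$$\varepsilon_i^{-1}d_\rho(E_i,F_i)\to\rho^{-1}\|v\|_\rho .$$

## 4. Non-concentration for two minimizers

A sequence $E_i$ is *tame on $A_i$ above $s_i$* if every subsequential limit of $(E_i-X_i)/\rho_i$ is a model whenever $X_i\in A_i$, $\rho_i\to0$ and $s_i/\rho_i\to0$.

**Proposition 5.** Let $2<\gamma<3$. Let $E_i,F_i$ be minimizers in $B_4$ and let $\Pi_i$ be subspaces. Suppose $E_i$ is tame on $\Pi_i^\perp\cap B_3$ above $s_i$. Put
$$\eta_i=d_4(E_i,F_i)+T_{\Pi_i}(4)+s_i^{1+\gamma},$$
with $T$ computed on $E_i$. Then there is $K$ such that, for large $i$,
$$|((G-z)\triangle E_i)\cap B_\rho(X)|\le K\eta_i\rho^{n-\gamma}$$
for $G\in\{E_i,F_i\}$, $z\in\Pi_i$, $X\in\Pi_i^\perp$ and $|z|,|X|,\rho\le1$.

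*Proof.* Put $\delta=3-|X+z|$. Let $S_i$ be the supremum of
$$(\delta/\rho)^{n-\gamma}\,|((G-z)\triangle E_i)\cap B_\rho(X)|$$
over $G$, $z\in\Pi_i$, $X\in\Pi_i^\perp$ and $0<\rho\le\delta$. This expression is trivially at most $K\rho^{1+\gamma}$, and by (2) it is at most $K(\delta/\rho)^{n-\gamma}\eta_i$.

Suppose $S_i/\eta_i\to\infty$, and choose $G_i,z_i,X_i,\rho_i$ giving at least $S_i/2$. The two bounds force $\rho_i/\delta_i\to0$ and $s_i/\rho_i\to0$. Set
$$\tilde E_i=(E_i-X_i)/\rho_i,\qquad \tilde G_i=(G_i-z_i-X_i)/\rho_i,\qquad \varepsilon_i=d_1(\tilde E_i,\tilde G_i)>0.$$
By tameness, $\tilde E_i$ converges to a model. For $X\in\Pi_i^\perp$ and $z\in\Pi_i$,
$$|((G_i-z_i)\triangle E_i)\cap B_\rho(X+z)|\le|((G_i-z_i-z)\triangle E_i)\cap B_\rho(X)|+|((E_i-z)\triangle E_i)\cap B_\rho(X)|.$$
If $|X-X_i|,|z|,\rho\le\delta_i/4$, both terms on the right occur in the supremum, with $\delta\ge\delta_i/2$. Therefore $\tilde E_i,\tilde G_i$ satisfy (4), with a fixed $K$, on balls exhausting $\mathbb R^{n+1}$.

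If $\varepsilon_i\not\to0$, the limit contradicts Lemma 4(b). If $\varepsilon_i\to0$, the field of $\tilde G_i$ is nonzero and contradicts Lemma 4(a). ∎

A sequence of models is tame everywhere above $0$. So, taking $\Pi_i=\{0\}$, we can always linearize over models. This gives a variant of the Liouville theorems of [S2, ES].

**Lemma 6.** Let $m=7$. An entire minimizer $F$ with $d_R(F,\mathbf C)=O(R^{-5/2})$ as $R\to\infty$ is some $M_\lambda$.

*Proof.* Put $\mathcal E(R)=\inf_\lambda d_R(F,M_\lambda)$. We claim that for a fixed small $\theta$ and all large $R$,
$$\mathcal E(\theta R)\le\theta^{-9/4}\mathcal E(R).$$
Suppose this fails along $R_i\to\infty$. Linearize $F/R_i$ over the closest $M_{\lambda_i}$, with $\varepsilon_i=\mathcal E(R_i)$. Here $\lambda_i\to0$. By Lemma 3, the field $v$ satisfies $\theta^{-1}\|v-cr^{-2}\|_\theta\le K\theta^{-2}$ for some $c$.

By (F4), $M_{\lambda_i+c\varepsilon_i}$ is $O(\varepsilon_i)$-close to $M_{\lambda_i}$ and has field $cr^{-2}$. Linearizing over it instead gives $\mathcal E(\theta R_i)\le(K\theta^{-2}+o(1))\varepsilon_i$. This is a contradiction for small $\theta$.

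Iterating the claim gives $\mathcal E(R)\le K\theta^{-9j/4}(\theta^{-j}R)^{-5/2}\to0$ as $j\to\infty$. So $\mathcal E(R)=0$ for all large $R$. ∎

## 5. Linearization at a singular point

Fix a closed interval containing the density of $C_0$ and none of the other four listed densities. Let $\mathcal C$ be either the set of all nonflat minimizing cones in $\mathbb R^{n+1}$ with density in this interval, or the subset of quadratic cylinders. In both cases $\mathcal C$ is compact. Consider the following property.

> $(I_h)$: There is $\delta_0>0$ such that every $C\in\mathcal C$ with $d_1(C,\mathcal Q)\le\delta_0$ and $\dim\operatorname{spine}C\ge h$ lies in $\mathcal Q$.

Property $(I_k)$ holds. Indeed, the Jacobi fields of the link of $C_0$ are rotations, so the implicit function theorem shows that the link is isolated modulo rotations. Choose $\delta_0$ to serve for $(I_{k-1})$ too, if that holds. Put
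$$\widehat T_\Pi(\rho)=T_\Pi(\rho)+\big(d_\rho(E,\mathcal Q)-\delta_0\big)_+ .$$

Fix a small $\sigma>0$ such that $\Lambda$ misses $[1-2\sigma,1)$, $2-\sigma$ and $\frac73-2\sigma$. Put
$$b=(\tfrac43-2\sigma)/(1-\sigma)\in(1,\tfrac43).$$

A minimizer $E$ in $B_{1/\delta}$ is *$\delta$-conical* if $d_\rho(E,\mathcal C)\le\delta$ for all $0<\rho\le1/\delta$. The pair $(E,\Pi)$ is *$\delta$-admissible* if $E$ is $\delta$-conical and one of the following holds.

**(A)** $\dim\Pi=k$.

**(B)** $\dim\Pi=k-1$, $m=7$, $(I_{k-1})$ holds, and for all $k$-planes $P$ and $0<\rho\le R\le1/\delta$,
$$0<\widehat T_P(R)\le K_0(R/\rho)^{1-\sigma}\widehat T_P(\rho).\tag{5}$$

Here $K_0$ is fixed, and later constants may depend on it. These conditions persist under zooming in. A sequence is *conical* or *admissible* if the condition holds with $\delta_i\to0$.

For an admissible sequence and positive numbers $\tau_i,\varepsilon_i$, consider the hypothesis
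$$\widehat T_{\Pi_i}(\rho)\le\tau_i\max(\rho^{-\sigma},\rho)\ \text{ for }0<\rho\le R_i,\qquad R_i\to\infty,\qquad\tau_i^b\le K\varepsilon_i.\tag{L}$$

**Proposition 7.** Assume (L) and $\varepsilon_i\to0$. Then $E_i$ converges to a cone in $\mathcal Q$, and the following hold.

(a) Minimizers $F_i$ with $d_R(E_i,F_i)\le K\varepsilon_iR^N$ for $1\le R\le R_i$ satisfy (4) on every bounded set.

(b) Suppose Killing fields $Y_i$ converge to a constant $z$ and satisfy $\|Y_i\|_R\le K\varepsilon_iR^N$ for $1\le R\le R_i$. Then $\varepsilon_i^{-1}Y_i\cdot\nu$ converges to a mild field $w$, and $\varepsilon_i^{-1}\|Y_i\|_R\to\|w\|_R$. The field of $e^{-tY_i}E_i$ is $-\int_0^tw(\cdot+sz)\,ds$.

Step 1 below is first proved in case (A). This gives the proposition and Lemmas 8–10 in case (A). Section 6 uses only these to prove Step 1 in case (B). All other arguments apply to both cases.

*Proof.* Fix $\gamma\in(2,3)$ and put $s_i=\tau_i^{1/(1+\gamma)}$.

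*Step 1: $E_i$ is tame above $s_i$ on bounded subsets of $\Pi_i^\perp$.* Take $X_i,\rho_i$ as in the definition and put $\ell_i=\max(|X_i|,\rho_i)$. By (L), $\widehat T_{\Pi_i}(\ell_i)\to0$. By $(I_{\dim\Pi})$, the sets $E_i/\ell_i$ converge to a cone in $\mathcal Q$ whose spine contains $\Pi=\lim\Pi_i$. The same holds for $E_i$ itself.

If $\rho_i/\ell_i\not\to0$, the blow-up is a translate of this cone. Otherwise $X_i/\ell_i$ converges to a unit vector $e\perp\Pi$. If $e$ is not in the spine, the blow-up is a half-space or trivial. In case (A) the spine is $\Pi$, so this always happens.

*Step 2: $E_i$ is tame above $s_i$ on all bounded sets.* Apply Proposition 5, rescaled, with $F_i=E_i$. It gives
$$|((E_i-z)\triangle E_i)\cap B_\rho(X)|\le K(s_i/\rho)^{1+\gamma}\rho^{n+1}.$$
So blow-ups at $X_i+z_i$ and at $X_i$ agree when $s_i/\rho_i\to0$.

*Step 3: proof of (a).* Choose $\gamma$ near $2$ and $\gamma'$ near $3$ with $(1+\gamma')/(1+\gamma)\ge b$. Then $s_i^{1+\gamma'}\le K\varepsilon_i$. Apply Proposition 5 with the subspace $\{0\}$ and the exponent $\gamma'$.

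*Step 4: proof of (b).* The vector $z$ lies in the spine, since $\|Y_i\|_1\to0$. By (2) and (a), the sets $e^{-tY_i}E_i$ satisfy (4) with exponent $\gamma'$, uniformly in $t\in[0,1]$.

Near a point of regularity scale $\varrho$, write their boundaries as graphs $f_t$ for $0\le t\le c\varrho$. Interior estimates give
$$\varrho^{-1}|f_t-f_0|+|\nabla(f_t-f_0)|\le K\varepsilon_i\varrho^{-1-\gamma'}.$$
The derivative $\partial_tf_t$ is a Lipschitz function of $(f_t,\nabla f_t)$ that does not depend on $t$. So $\partial_tf_t-\partial_tf_0$ obeys the same bound. Integrating over $[0,c\varrho]$ gives
$$|Y_i\cdot\nu|\le K\varepsilon_ir_{E_i}^{-1-\gamma'}.$$
By (F2), the functions $\varepsilon_i^{-1}Y_i\cdot\nu$ are uniformly integrable. They are Jacobi fields, so they converge smoothly on the regular part to some $w$, with convergence of norms.

Integrating the normal velocity shows that the field of $e^{-tY_i}E_i$ is $v_t=-\int_0^tw(\cdot+sz)\,ds$. By Lemma 3, the $v_t$ lie in a finite-dimensional space of mild fields that is invariant under $\partial_z$. Hence $w=\int_0^1\partial_zv_t\,dt-v_1$ is mild. ∎

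The next lemma plays the role of a three-annulus lemma.

**Lemma 8.** Let $(E_i,\Pi_i)$ be admissible, let minimizers $F_i$ converge to a cone, and let Killing fields $Y_i$ converge to a constant. Let $N_i(R)$ be a sum of some of $\widehat T_{\Pi_i}(R)$, $\|Y_i\|_R$ and $d_R(E_i,F_i)$. Suppose (L) holds with $\varepsilon_i=N_i(1)>0$. If $a\neq0$ and $a+1\notin\Lambda$, it is impossible that
$$N_i(R)\le KR^aN_i(1)\qquad\text{for }R_i^{-1}\le R\le R_i .$$

*Proof.* If $\varepsilon_i\to\varepsilon>0$, scale invariance of the limits gives $N_i(R)\to\varepsilon$ for every $R$. This is absurd, since $a\ne0$.

If $\varepsilon_i\to0$, apply Proposition 7 to the terms present in $N_i$, using an orthonormal basis of $\Pi_i$ for $T_{\Pi_i}$. The resulting fields have norm at most $KR^a$ or $KR^{a+1}$ for all $R>0$. Neither exponent is in $\Lambda$, so the fields vanish. Also $\widehat T_{\Pi_i}(1)=T_{\Pi_i}(1)$ for large $i$. Thus $N_i(1)=o(\varepsilon_i)$, a contradiction. ∎

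**Lemma 9.** There are $\delta,K$ with the following property. If $(E,\Pi)$ is $\delta$-admissible and $F$ is $\delta$-conical, then $N(\rho)=\widehat T_\Pi(\rho)+d_\rho(E,F)$ satisfies
$$N(\rho)\le K\rho^{-\sigma}N(1)\qquad(\rho\le1).$$

*Proof.* Take counterexamples with $\delta_i\to0$ and $K_i\to\infty$. Since $N_i$ is bounded, $\rho^\sigma N_i(\rho)$ has a maximum on $(0,1]$, at some $\rho_i$.

We have $N_i(1)\to0$, so $E_i$ converges to a cone in $\mathcal Q$. For $\rho$ bounded away from $0$ this gives $\widehat T=T$, and hence $N_i(\rho)\le\rho^{-n-1}N_i(1)$. Therefore $\rho_i\to0$. Rescaling by $\rho_i$ contradicts Lemma 8 with $a=-\sigma$. ∎

**Lemma 10.** In the setting of Proposition 7:

(a) The field $w$ has no component of negative degree.

(b) If $F_i$ is conical, its field has no component of degree less than $1$.

(c) Suppose also that $m=7$, that $\widehat T_{\Pi_i}(\rho)\le\tau_i\rho^{1-\sigma}$ for $\rho\le1$, and that $\sup_{\rho\le1}\rho^{-1/3}d_\rho(E_i,F_i)<\infty$ for each $i$. Then the field of $F_i$ has no component of degree $1$ either.

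*Proof.* In the three cases, take respectively
$$(N_i(\rho),a)=(\|Y_i\|_\rho,\,-2\sigma),\qquad(d_\rho(E_i,F_i),\,-2\sigma),\qquad(d_\rho(E_i,F_i),\,\tfrac13).$$
The number $S_i=\sup_{\rho\le1}\rho^{-a}N_i(\rho)$ is finite. By Lemma 3, a forbidden component forces $S_i/\varepsilon_i\to\infty$.

Choose $\rho_i$ giving at least $S_i/2$. Then $\rho_i\to0$ and $N_i(\rho_i)\ge\varepsilon_i\rho_i^a$. After rescaling by $\rho_i$, (L) holds with $N_i(\rho_i)$ in place of $\varepsilon_i$. The new $\tau_i$ is $\tau_i\rho_i^{-\sigma}$ in (a) and (b), and $\tau_i\rho_i^{1-\sigma}$ in (c). This contradicts Lemma 8. ∎

## 6. Step 1 in case (B)

In the remaining situation, $\tilde E_i=E_i/\ell_i$ converges to a cone in $\mathcal Q$ with spine $P=\Pi\oplus\mathbb Re$. Also $X_i/\ell_i\to e$ and $\rho_i/\ell_i\to0$. All quantities in this section refer to $\tilde E_i$.

Let the $k$-plane $P_i$ minimize $\widehat T_{P_i}(1)$, and let $t_i$ be the minimum. Then $0<t_i\to0$ and $P_i\to P$. By (5) and Lemma 9 in case (A),
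$$\widehat T_{P_i}(\rho)\le Kt_i\max(\rho^{-\sigma},\rho^{1-\sigma})\tag{6}$$
up to scales tending to infinity. So case (A) applies to $(\tilde E_i,P_i)$.

Suppose first that $t_i\le K\tau_i\ell_i^{-\sigma}$. By Step 2 in case (A), $\tilde E_i$ is tame above $t_i^{1/(1+\gamma)}\le Ks_i/\ell_i$, and we are done.

Otherwise $T_{\Pi_i}(R)=o(t_i)$ for every $R$. Let $z_i\to e$ be the projection of $X_i/\ell_i$ to $P_i$, and let $w=\lim t_i^{-1}z_i\cdot\nu$. By (6), $w$ is homogeneous of degree $0$. By (2), translating along $\Pi_i$ changes $\tilde E_i$ by $o(t_i)$, so $w$ is $\Pi$-invariant. Writing $y_1=y\cdot e$, (F5) gives
$$w=c\,r^{-2}\big(y_1^2-\tfrac13r^2\big)+\xi\cdot\nu$$
for a vector $\xi$. If $c=0$, the plane $\Pi_i\oplus\mathbb R(z_i-t_i\xi)$ would have $\widehat T(1)=o(t_i)$, contrary to the choice of $P_i$. So $c\ne0$.

The field of $\tilde E_i-z_i$ is $-\int_0^1w(\cdot+se)\,ds$, and it has the nonzero component $-\frac c3r^{-2}$. Let $\lambda_i$ maximize $\rho^{5/2}D_i(\rho)$ on $(0,1]$, where $D_i(\rho)=d_\rho(\tilde E_i,\tilde E_i-z_i)$. As in Lemma 10, $\lambda_i\to0$ and
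$$D_i(\lambda_i)\ge t_i\lambda_i^{-5/2},\qquad D_i(\rho)\le(\lambda_i/\rho)^{5/2}D_i(\lambda_i)\quad(\rho\le1).$$

Lemma 8 in case (A), with $a=-\frac52$, shows that $D_i(\lambda_i)\not\to0$. Since $t_i\le K\lambda_i^{5/2}$, (6) shows that every limit of $\tilde E_i$ at scales in $[\lambda_i,1]$ is a cone in $\mathcal Q$ with spine $P$.

By Lemma 6, $(\tilde E_i-z_i)/\lambda_i$ therefore converges to a rotated $M_\lambda$ with $\lambda\ne0$, which is smooth. At scales much larger than $\lambda_i$, the limits of $\tilde E_i-z_i$ are cones in $\mathcal Q$ with spine $P$.

Finally, let $X_i'=X_i/\ell_i-z_i\in P_i^\perp$, and rescale about $z_i$ by $\max(|X_i'|,\rho_i/\ell_i,\lambda_i)$. The limit is a model. If $\rho_i/\ell_i$ is comparable to this scale, we are done. If not, the required blow-up is centered at a nonsingular point of the limit, so it is a half-space or trivial. ∎

## 7. Fast and slow points

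Let $0$ be a singular point of $E$ whose tangent cones all lie in $\mathcal C$. For any $\delta$, the set $E/\rho$ is $\delta$-conical for small $\rho$. We call the point

- *$h$-fast* if $\widehat T_\Pi(\rho)=O(\rho^{1-\sigma})$ for some $h$-plane $\Pi$;
- *$h$-slow* if (5) holds, for some $K_0$, for all $h$-planes and all small $\rho\le R$, and if $\rho^{\sigma-1}\min_{\dim\Pi=h}\widehat T_\Pi(\rho)\to\infty$ as $\rho\to0$.

**Lemma 11.** The point is $k$-fast or $k$-slow. If it is $k$-slow, $m=7$ and $(I_{k-1})$ holds, then it is $(k-1)$-fast or $(k-1)$-slow.

*Proof.* Let $h=k$ or $k-1$ accordingly, and put $\phi_\Pi(\rho)=\rho^{\sigma-1}\widehat T_\Pi(\rho)$. Apply Lemma 8 with $a=1-\sigma$, using Lemma 9 to verify (L). It gives $L$ and $r_1$ such that
$$\phi_\Pi(\rho)\le\tfrac12\sup_{[\rho/L,\,L\rho]}\phi_\Pi$$
for all $h$-planes $\Pi$ and $\rho\le r_1/L$. So the supremum over $[\rho/L,r_1]$ is attained within a factor $L$ of an endpoint. By Lemma 9,
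$$\sup_{[\rho,r_1]}\phi_\Pi\le\max\{K\phi_\Pi(\rho),K_1\},$$
with constants independent of $\Pi$ and $\rho$.

If no $\phi_\Pi$ is bounded, the left side tends to infinity as $\rho\to0$. By compactness of the Grassmannian, it does so uniformly in $\Pi$. The point is then $h$-slow. ∎

**Lemma 12.** If $m=7$ and the point is $k$-fast, then $d_\rho(E,C)=O(\rho^{1/3})$ for some $C\in\mathcal Q$.

*Proof.* Let $\Pi$ be the plane in the definition. Let $\mathcal E(\rho)$ be the least $d_\rho$-distance from $E$ to a cone in $\mathcal Q$ with spine $\Pi$. By $(I_k)$, $\mathcal E(\rho)\to0$.

Given $\rho_i\to0$, linearize $E/\rho_i$ over the closest such cone $C_i$, with $\varepsilon_i=\max(\mathcal E(\rho_i),\rho_i^{1/3})$. The field is $\Pi$-invariant, because $T_\Pi(\rho_i)=o(\varepsilon_i)$. Lemma 9, applied to $C_i$ and $F=E/\rho_i$, excludes degrees below $1$. So the field is a rotation of $\Pi^\perp$ plus terms of degree above $1.4$.

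Rotating $C_i$ and using Lemma 3 gives $\mathcal E(\theta\rho_i)\le(K\theta^{0.4}+o(1))\varepsilon_i$. Thus, for a fixed small $\theta$ and all small $\rho$,
$$\mathcal E(\theta\rho)\le\theta^{1/3}\max(\mathcal E(\rho),\rho^{1/3}).$$
Hence $\mathcal E(\rho)=O(\rho^{1/3})$, and the closest cones converge at that rate. ∎

## 8. Comparing two singular points

Call $(E,E',x')$ a *$\delta$-pair* if $E$ and $E'-x'$ are $\delta$-conical, $|x'|\le1$, and $\partial E,\partial E'$ are equal or disjoint.

By (F1), for small $\delta$, either $E'$ or its complement is $d_R$-close to $E$ at each scale $R\in[|x'|,1]$. By continuity the choice does not depend on $R$. We always make this choice.

**Proposition 13.** (a) Given $\eta>0$, there are $\delta,K$ such that every $\delta$-pair with $(E,\Pi)$ $\delta$-admissible and $|x'|\le\rho\le1$ satisfies
$$\sup_{\rho\le R\le1}R^{\sigma-1}\big(\|x'/\rho\|_R+d_R(E,E')\big)\le\eta\sup_{\rho\le R\le1}R^{\sigma-1}\widehat T_\Pi(R)+K .$$

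(b) Let $m=7$. There are $\delta,K$ with the following property. Consider a $\delta$-pair with $0<\rho=|x'|\le\delta$. Suppose that for some $k$-plane $\Pi$, some $C,C'\in\mathcal Q$ and all $R\le1$,
$$\widehat T_\Pi(R)\le R^{1-\sigma},\qquad d_R(E,C)\le R^{1/3},\qquad d_R(E'-x',C')\le R^{1/3}.$$
Then $d_R(E,E')\le K(R/\rho^{4\sigma})^{4/3-2\sigma}$ for $\rho\le R\le\rho^{4\sigma}$.

*Proof.* In each case we choose a Killing field $Y$ with $e^Y(0)=x'$, an exponent $a$ and a top scale $L$.

For (a), take $Y=x'$, $a=1-\sigma$ and $L=1$.

For (b), assume (a) is proved. Together with (2), it gives $d_\rho(E,E'-x')\le K\rho^{1-\sigma}$. By Lemma 9, $d_{\rho^3}(E,E'-x')\le K\rho^{1-3\sigma}$, and so $d_1(C,C')\le K\rho^{1-3\sigma}$. Hence $C'=OC$ for a rotation with $|O-I|\le K\rho^{1-3\sigma}$.

Let $Y$ be the logarithm of the motion $X\mapsto x'+OX$. Take $a=\frac43-2\sigma$ and $L=\rho^{4\sigma}$. Then $|Y-x'|\le K\rho^{1+\sigma}$ on $B_L$, and
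$$d_R(E,e^{-Y}E')\le2R^{1/3}\qquad(R\le1).\tag{7}$$

The rest of the proof is common to both parts. Take counterexamples with $\delta_i\to0$ and $K_i\to\infty$. Put
$$N_i(R)=\|Y_i/\rho_i\|_R+d_R(E_i,E_i').$$
Let $\ell_i$ maximize $R^{-a}N_i(R)$ on $[\rho_i,L_i]$, and set $\varepsilon_i=N_i(\ell_i)$. The function $N_i$ is bounded, while $(L_i/\ell_i)^a\varepsilon_i\to\infty$. So $\ell_i/L_i\to0$.

Rescale by $\ell_i$. Then (L) holds. In (a), this follows from the failure of the inequality and from Lemma 9, with $\tau_i=K\varepsilon_i/\eta$. In (b), take $\tau_i=\ell_i^{1-\sigma}$, so that $\tau_i^b=\ell_i^a\le\varepsilon_i$.

By (F1), the rescaled $E_i$ and $E_i'$ converge to the same cone. Lemma 8 excludes $\rho_i/\ell_i\to0$, so $\rho_i/\ell_i\to t>0$. By (F1) again, $z=\lim x_i'/\rho_i$ lies in the spine. Hence $\varepsilon_i\to0$.

Proposition 7 now gives the field $u$ of $E_i'$ and the field $w$ of $Y_i/\rho_i$. Both are finite sums of components of degree at most $a$, and
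$$\|u\|_1+\|w\|_1=1.\tag{8}$$

The boundaries do not cross, so $u$ has one sign, and so does its top-degree component. That component cannot be orthogonal to $r^{-\alpha}$. Thus $u=cr^{-\alpha}$.

The rescaled sequence $e^{-Y_i}E_i'$ is conical at the origin, and its field is
$$W=cr^{-\alpha}-\int_0^tw(\cdot+sz)\,ds.$$
In (a), all components of $W$ have degree below $1$, so $W=0$ by Lemma 10(b). In (b), they have degree at most $1$, so $W=0$ by (7) and Lemma 10(b),(c).

Translation along the spine preserves the top-degree component of $w$. So $W=0$ forces $w$ to be a multiple of $r^{-\alpha}$. Lemma 10(a) gives $w=0$, and then $c=0$. This contradicts (8). ∎

## 9. Proof of Theorem 2

The next two lemmas are the separation and covering arguments of [CMS2, CMSW, FRS], in the form we need.

For a nonflat cone $C$ with spine of dimension $n-j$, put $\underline\alpha(C)=a_j$ if $C$ is exotic and $j\in\{7,8\}$. Otherwise put $\underline\alpha(C)=\kappa_j$.

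Choose $c_0>0$ such that every minimizing cone has a point on $\partial B_1$ of regularity scale at least $2c_0$. Put
$$\mathcal R_\rho(E)=\{X\in\partial E\cap\partial B_\rho:r_E(X)\ge c_0\rho\},\qquad\operatorname{sep}_\rho=\operatorname{dist}(\mathcal R_\rho(E),\partial E').$$
For a $\delta$-pair with $|x'|\le\rho\le1$, interior estimates give $\operatorname{sep}_\rho\le K\rho\,d_{2\rho}(E,E')$.

**Lemma 14.** For each small $\theta$ there is $\delta$ with the following property. For every $\delta$-conical $E$ there is $C\in\mathcal C$ with $d_1(E,C)\le\theta$ such that every $\delta$-pair $(E,E',x')$ satisfies
$$\operatorname{dist}(x',\operatorname{spine}C)\le\theta,\qquad\operatorname{sep}_1\le\theta^{\underline\alpha(C)-\sigma}\operatorname{sep}_\theta .$$

*Proof.* Let $u>0$ be a Jacobi field on the regular part of a cone $C$, and let $0<\beta<\alpha(C)$. Choose a smooth precompact domain in the regular part of the link whose first Dirichlet eigenvalue is below $-\beta(n-2-\beta)$. Let $\varphi>0$ be its first eigenfunction.

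Integration by parts shows that $g(\rho)=\rho^\beta\int u(\rho\,\cdot)\varphi$ satisfies $(\rho^{n-1-2\beta}g')'\le0$. Since $g>0$ on $(0,\infty)$ and $n-1-2\beta>1$, it follows that $g'\le0$. The regular part is connected, so Harnack's inequality gives
$$\sup_{\mathcal R_1(C)}u\le H\theta^\beta\inf_{\mathcal R_\theta(C)}u,$$
with $H$ locally uniform in $C$.

The definition of $\underline\alpha$ involves finitely many classes of cones. By (F3), each class lies in a compact set on which $\alpha$ is at least the value assigned to that class. So one $H$ works for all cones, with $\beta=\underline\alpha(C)-\sigma/2$. Take $\theta$ so small that $H\theta^{\sigma/2}<1$.

Now take counterexamples with $\delta_i\to0$, and let $C=\lim E_i$. The first inequality holds for large $i$ by (F1). The normalized heights of $\partial E_i'$ over $\partial E_i$ converge to a positive Jacobi field, so the second also holds for large $i$. This is a contradiction. ∎

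**Lemma 15.** Let $S\subset\mathbb R^{n+1}$ and $f:S\to\mathbb R$. Suppose that for each $x\in S$ there are integers $\ell_j(x)\in[0,n]$ and a constant $K_x$ such that, for all large $J$:

- $S\cap B_{\theta^J}(x)$ lies within $\theta^{J+1}$ of an affine $\ell_J(x)$-plane;
- $|f-f(x)|\le K_x\theta^{\ell_0(x)+\dots+\ell_{J-1}(x)-DJ}$ on that set.

Then $\dim(S\cap f^{-1}(t))\le D+K(n)/|\log\theta|$ for almost every $t$.

*Proof.* After a countable decomposition, $S$ is bounded, and both $K_x$ and the threshold for $J$ are uniform.

By induction on $J$, the points with given $(\ell_0,\dots,\ell_{J-1})$ are covered by $K\,K(n)^J\theta^{-\sum\ell_j}$ balls of radius $\theta^J$ centered at such points. Let $N_J(t)$ count the balls, over all $(n+1)^J$ sequences, that meet $S\cap f^{-1}(t)$. Then $N_J$ has a measurable majorant with integral at most $K\,K(n)^J\theta^{-DJ}$.

If $D'>D+\log K(n)/|\log\theta|$, it follows that $\sum_JN_J(t)\theta^{D'J}<\infty$ for almost every $t$. This bounds the upper box dimension by $D'$. If $D'<0$, it gives $N_J(t)=0$ for large $J$. ∎

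*Proof of Theorem 2.* Cover $[1,\infty)$ by five intervals as in §5. It suffices to treat, for each $\mathcal C$, the singular points whose tangent cones all lie in $\mathcal C$. For (a) we take $\mathcal C$ to consist of quadratic cylinders, and for (b) we take the full class. Let $D_*$ be the asserted bound.

Put $D(C)=\dim\operatorname{spine}C-1-\underline\alpha(C)$. By (F3),
$$D\le D_*\ \text{ on }\mathcal C\setminus\mathcal Q,\qquad D=\begin{cases}n-10,&m=7,\\ n-12+\sqrt2,&m=8,\end{cases}\quad\text{on }\mathcal Q.\tag{9}$$

Fix small $\sigma$ and then small $\theta\le\delta_0$. Split the points into countably many pieces according to three things: their type in Lemma 11; the size of the constants in §7; and a scale below which the properties in §7 hold and the point is $\delta$-conical. Here $\delta$ is as small as $\theta$ and those constants require.

Let $S$ be one piece, rescaled so that these properties hold from scale $1/\delta$ downward. At $k$-fast points, zooming in further makes the constants in the decay estimates at most $1$.

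Any two points of $S$ at distance at most $1$ give a $\delta$-pair. Translate a given $x\in S$ to the origin. Let $C_j$ be the cone from Lemma 14 at scale $\theta^j$, and put $\ell_j=\dim\operatorname{spine}C_j$. By (1) and Lemma 14, every $x'\in S\cap B_{\theta^J}$ satisfies
$$|\mathfrak t(E')-\mathfrak t(E)|\le K_x\,\theta^{\sum_{j<J}(1+\underline\alpha(C_j)-\sigma)}\,d_{2\theta^J}(E,E').\tag{10}$$
Up to an error $O(\sigma+1/|\log\theta|)$, Lemma 15 now gives the bound $\max_{\mathcal C}D$. We improve this according to the type of the point.

*Fast points.* At an $h$-fast point, Proposition 13(a) bounds the last factor of (10) by $K\theta^{(1-\sigma)J}$. This lowers the bound by $1$.

At a $k$-fast point with $m=7$, use Lemma 12 and Proposition 13(b) instead. They bound that factor by $K\theta^{(4/3-8\sigma)J}$ when $\theta^{J+1}\le|x'|<\theta^J$. The resulting estimate for $|\mathfrak t(E')-\mathfrak t(E)|$ decreases with $J$, so it holds on all of $S\cap B_{\theta^J}$. This lowers the bound by $\frac43$.

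*Slow points.* At an $h$-slow point, we claim that we may take $\ell_j=h-1$ whenever $C_j\in\mathcal Q$ and $j$ is large.

At such a scale $\rho=\theta^j$ we have $\widehat T=T$. Let $\tau>0$ be the minimum of $T_\Pi(\rho)$ over $h$-planes. Proposition 13(a) and slowness give
$$\|x'/\rho\|_\rho\le2\eta K_0\tau\qquad\text{for all }x'\in S\cap B_\rho .$$
If the claim failed, we could choose $h$ points of $S\cap B_\rho$, each at distance at least $\theta\rho$ from the span of its predecessors. Their span $\Pi'$ would satisfy $T_{\Pi'}(\rho)\le K(\theta)\eta K_0\tau$. For small $\eta$ this is less than $\tau$, a contradiction.

*Conclusion.* If $m=8$, the bound is now $\max(n-13+\sqrt2,D_*)=D_*$ at both fast and slow points.

If $m=7$, the $k$-fast points have the bound $\max(n-10,D_*)-\frac43\le D_*$. The $k$-slow points have the bound $\max(n-11,D_*)$. When $(I_{k-1})$ holds, the second dichotomy of Lemma 11 improves the latter to $\max(n-12,D_*)=D_*$.

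Property $(I_{k-1})$ always holds in (a), since quadratic cylinders form finitely many orbits. If it fails in (b), then $C_0\times\mathbb R$ is a limit of exotic cones. In that case $a_8\le2$, and so $n-11\le D_*$ already.

Letting $\sigma,\theta\to0$ along a sequence finishes the proof. ∎

## 10. Proof of Theorem 1

By [CMS2, §6], after an arbitrarily small perturbation of $\Gamma$ there is a smooth family $(\Gamma_s)_{|s|\le s_0}$ through it with the following properties.

- All minimizers with boundary $\Gamma_s$ have multiplicity one.
- Minimizers for different $s$ have disjoint supports.
- Near their boundary, they are graphs over a fixed collar, with boundary value $s$.

Choose any minimizer $T_s$ for each $s$. In a small ball away from the boundaries, decompose the $T_s$ into minimizing boundaries. Give the pieces of $T_s$ the value $\mathfrak t=s$.

Condition (1) follows as at the end of [CMS2, §4]. Suppose it failed for $T_s$, a compact set $A$ and a sequence $s_i$. Then a limit of the $T_{s_i}$ would touch $T_s$ at a point of $A$. By disjointness, $s_i\to s$. By the strong maximum principle, the limit contains the corresponding component of $T_s$, and this component has nonempty boundary.

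The convergence is smooth on compact subsets of its regular part, up to the boundary. The height difference has one sign, solves a linear elliptic equation, and has boundary value $s_i-s$. A boundary barrier and Harnack's inequality bound its absolute value below by $c|s_i-s|$ near the touching point. This is a contradiction.

Countably many balls and parameter intervals cover all singular points. So Theorem 2 gives (a) and (b) for $T_s$, for almost every $s$. The choice of $T_s$ was arbitrary, so we may choose a minimizer violating (a) or (b) whenever one exists. Hence, for almost every $s$, every minimizer with boundary $\Gamma_s$ satisfies both. ∎

## References

[CN] J. Cheeger, A. Naber, *Quantitative stratification and the regularity of harmonic maps and minimal currents*, Comm. Pure Appl. Math. 66 (2013).

[CMS1] O. Chodosh, C. Mantoulidis, F. Schulze, *Generic regularity for minimizing hypersurfaces in dimensions 9 and 10*, arXiv:2302.02253.

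[CMS2] O. Chodosh, C. Mantoulidis, F. Schulze, *Improved generic regularity of codimension-1 minimizing integral currents*, Ars Inven. Anal. (2024), Paper No. 3.

[CMSW] O. Chodosh, C. Mantoulidis, F. Schulze, Z. Wang, *Generic regularity for minimizing hypersurfaces in dimension 11*, arXiv:2506.12852.

[ES] N. Edelen, G. Székelyhidi, *A Liouville-type theorem for cylindrical cones*, Comm. Pure Appl. Math. 77 (2024).

[FRS] A. Figalli, X. Ros-Oton, J. Serra, *Generic regularity of free boundaries for the obstacle problem*, Publ. Math. IHÉS 132 (2020).

[HS] R. Hardt, L. Simon, *Area minimizing hypersurfaces with isolated singularities*, J. Reine Angew. Math. 362 (1985).

[Li] X. Li, *Minkowski content estimates for generic area minimizing hypersurfaces*, arXiv:2312.02950.

[S1] L. Simon, *Uniqueness of some cylindrical tangent cones*, Comm. Anal. Geom. 2 (1994).

[S2] L. Simon, *A Liouville-type theorem for stable minimal hypersurfaces*, Ars Inven. Anal. (2021), Paper No. 5.

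[Sz] G. Székelyhidi, *Minimal hypersurfaces with cylindrical tangent cones*, arXiv:2107.14786.

[Z] J. J. Zhu, *First stability eigenvalue of singular minimal hypersurfaces in spheres*, Calc. Var. Partial Differential Equations 57 (2018).
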